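# The relative Lehmer problem for elliptic curves, with and without complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ratazzi proved that a non-torsion point of degree $D$ over $K^{\rm ab}$ on a CM elliptic curve has Néron–Tate height $\gg D^{-1}(\log\log 5D/\log 2D)^{13}$. We lower the exponent $13$ to a number smaller than $4$. We also remove the CM hypothesis at the cost of a factor $D^{\varepsilon}$, for every curve with infinitely many supersingular primes, and with the degree measured over $K^{\rm ab}(E_{\rm tors})$. In particular, David's relative Lehmer conjecture holds for every elliptic curve over $\mathbb Q$.

## 1. Introduction

Let $E$ be an elliptic curve over a number field $K$, with Néron–Tate height $\hat h$. Throughout, $P\in E(\overline K)$ is a non-torsion point.

### Previous results

*With complex multiplication.* Laurent [Lau] proved $\hat h(P)\gg D^{-1}(\log\log 3D/\log 2D)^3$ for the absolute degree $D=[K(P):K]$. For the relative degree $D=[K^{\rm ab}(P):K^{\rm ab}]$, Ratazzi [R, Théorème 1.1] proved
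$$\hat h(P)\gg \frac1D\Big(\frac{\log\log 5D}{\log 2D}\Big)^{13}.$$
Carrizosa [C] obtained relative bounds for CM abelian varieties. To my knowledge the exponent $13$ has not been improved for elliptic curves. For $\mathbb G_m$, the exponent $13$ of Amoroso and Zannier [AZ1] was lowered to $4$ by Amoroso and Delsinne [AD].

*Without complex multiplication.* For the absolute degree, Masser [Ma] proved $\hat h(P)\gg D^{-3}(\log 2D)^{-2}$. Mello [Me] recently proved $\hat h(P)\gg D^{-1}\exp(-c\sqrt{\log 3D})$ when $E$ has a supersingular prime.

David conjectured that $\hat h(P)\gg_\varepsilon D^{-1-\varepsilon}$ with $D$ the degree over $K(E_{\rm tors})$. Ratazzi conjectured that $\hat h(P)\gg D^{-1}$ with $D$ the degree over $K^{\rm ab}$ (see [R, Conjectures 1.3 and 1.4]). The case $D=1$ is due to Baker [B] and Silverman [Si1] for $K^{\rm ab}$, and to Habegger [H] for $\mathbb Q(E_{\rm tors})$; see Sahu [Sa] for extensions. To my knowledge, the bound $D^{-1-\varepsilon}$ was not known over either field for any non-CM curve.

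### New results

**Theorem 1.** *Let $E/K$ have complex multiplication. There are $\delta>0$ and $c(E/K)>0$ such that every non-torsion $P\in E(\overline K)$ satisfies*
$$\hat h(P)\ge \frac{c(E/K)}{D\,(\log 2D)^{4-\delta}},\qquad D=[K^{\rm ab}(P):K^{\rm ab}].$$
*One may take $\delta=\delta_0[K:\mathbb Q]^{-12}$ with an absolute constant $\delta_0>0$. If $K/\mathbb Q$ is abelian, one may take $\delta=1/6$.*

**Theorem 2.** *Let $E/K$ be an elliptic curve with infinitely many primes of supersingular reduction, and let $L=K^{\rm ab}(E_{\rm tors})$. For every $\varepsilon>0$ there is $c(E/K,\varepsilon)>0$ such that every non-torsion $P\in E(\overline K)$ satisfies*
$$\hat h(P)\ge \frac{c(E/K,\varepsilon)}{[L(P):L]^{1+\varepsilon}}.$$

By Elkies [E], the hypothesis of Theorem 2 holds whenever $\mathbb Q(j(E))$ has a real embedding. This includes every curve defined over $\mathbb Q$, with $K$ arbitrary. For these curves, Theorem 2 proves David's conjecture, and proves Ratazzi's conjecture up to $\varepsilon$. Division points of a fixed point show that the exponent $1$ is optimal. We do not obtain the conjectured bound $c/D$ itself.

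### Method

We apply an energy inequality, going back to Elkies [La2, VI §5] and Hindry–Silverman [HS], to families of Galois orbits that are $p$-adically congruent. Several ingredients are borrowed:

- Frobenius congruences come from Dobrowolski [Do], and the ramified/unramified dichotomy from [AZ1].
- The strengthening of a congruence by repeated multiplication by $p$ appears in [AZ2] and, at a supersingular prime, in [Me].
- Supersingular primes and central Galois elements were used in [H]. Sen's theorem has been used for height gaps; see [T].

Theorem 1 rests on two further points. Moderately ramified primes give congruent orbits with no increase in height. Also, a tame ramification index divides $p-1$, so it can be controlled by sieve methods.

The main new step for Theorem 2 is Lemma 8. It gives a congruence for a Galois action twisted by torsion points, and it replaces the descent used in the abelian case.

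## 2. Tools

Put $d=[K:\mathbb Q]$. For a place $v$ of $K$, let $d_v$ be its local degree. Let $\mu_v$ be the Galois-invariant probability measure on the places $w\mid v$ of $\overline K$. Absolute values extend the usual ones on $\mathbb Q$. We normalize $\hat h$ and the Néron functions $\lambda_w$ as in [Si2, Ch. VI], so that
$$\hat h(Q)=\sum_v\frac{d_v}d\int\lambda_w(Q)\,d\mu_v(w)\qquad(Q\ne0).$$
At a finite place of good reduction, $\lambda_w(Q)=\frac12\log^+|x(Q)|_w\ge0$ on a minimal model. For disjoint finite sets $Y,Y'\subset E(\overline K)$, put
$$(Y\cdot Y')=\sum_{v\text{ finite, good}}\frac{d_v}d\int\sum_{Q\in Y,\ Q'\in Y'}\lambda_w(Q-Q')\,d\mu_v(w).$$
Every term of this sum is non-negative.

### The energy inequality

**Lemma 1.** *There is $C_0=C_0(E/K)>0$ with the following property. Let $Y_1,\dots,Y_M$ be disjoint sets of $D$ points each, all of height at most $B$, and let $m_1,\dots,m_M\ge0$. Then*
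$$\sum_{i\ne j}m_im_j(Y_i\cdot Y_j)\le 4BD^2\Big(\sum m_i\Big)^2+C_0D\log(2MD)\sum m_i^2 .$$

*Proof.* List the $n=MD$ points as $Q_k$, and put $t_k=m_i$ if $Q_k\in Y_i$. We have $\hat h(Q_k-Q_l)\le4B$. It therefore suffices to prove, at the archimedean and the bad places, that
$$\sum_{k\ne l}t_kt_l\lambda_w(Q_k-Q_l)\ge -C\log(2n)\sum t_k^2. \tag{1}$$
Suppose that $\lambda_w\ge G-\kappa/n$ away from $0$, where $G$ is positive definite and $\kappa\ge 0$. By Cauchy–Schwarz, the left side of (1) is then at least $-(G(0)+\kappa)\sum t_k^2$. We find such a $G$ in each case.

At a place of potentially good reduction, take $G=0$ and $\kappa=0$.

At a place of potentially multiplicative reduction, Tate's formula gives $\lambda_w\ge \frac12\log|j(E)|_w\cdot B_2\circ r$. Here $r$ is a homomorphism to $\mathbb R/\mathbb Z$, and the periodic Bernoulli function $B_2$ has non-negative Fourier coefficients. Take the right side as $G$, with $\kappa=0$.

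At an archimedean place, $\lambda_w$ is a positive multiple of the mean-zero Green function of a flat torus. Let $H_u=\sum_\chi e^{-u|\chi|^2}\chi>0$ be the heat kernel, where $|\chi|^2$ is the Laplace eigenvalue of the character $\chi$. Away from $0$ we have $\lambda_w=\kappa\int_0^\infty(H_u-1)\,du$ for some $\kappa>0$. Take
$$G=\kappa\int_{1/n}^\infty(H_u-1)\,du=\kappa\sum_{\chi\ne1}|\chi|^{-2}e^{-|\chi|^2/n}\chi .$$
This is positive definite, and $G(0)\ll\log 2n$. ∎

### Congruences of divisors

Let $v\mid p$ be a place of good reduction, with uniformizer $\varpi$ and absolute ramification index $e$. Let $\mathcal E$ be the smooth model of $E$ at $v$. Fix $w\mid v$, with a corresponding embedding $\overline K\subset\overline K_v$.

Let $Y,Y'$ be effective divisors of degree $D$ on $E_{\overline K_v}$, and let $s\in\mathbb Q_{>0}$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $K_v^{\rm nr}$. We write
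$$Y\equiv Y'\pmod{p^s}$$
if the closures of $Y$ and $Y'$ in $\mathcal E_{\mathcal O}$ have the same restriction to $\mathcal O/p^s$.

For points this means equality in the group $\mathcal E(\mathcal O/p^s)$. The notation $Y+R$ always means the translate of $Y$ by the point $R$. If $Y\equiv Y'$ and $R\equiv R'$, then $Y+R\equiv Y'+R'$.

**Lemma 2.** *Let $F/K_v^{\rm nr}$ be a finite extension, with absolute ramification index $e_F$.*

*(a) If $Y,Y'$ are defined over $F$ and have the same reduction as cycles, then $Y\equiv Y'\pmod{p^{1/e_F}}$.*

*(b) Let $Y$ be defined over $F$, and let $\tau\in{\rm Gal}(\overline K_v/K_v)$ satisfy $\tau x\equiv x\pmod {p^s}$ for all $x\in\mathcal O_F$. Then $\tau Y\equiv Y\pmod{p^s}$.*

*(c) Let $\alpha$ be a $K$-endomorphism of $E$ whose reduction is purely inseparable of degree $q>1$. If $Y\equiv Y'\pmod{p^s}$, then $\alpha_*Y\equiv\alpha_*Y'\pmod{p^{\min(qs,\ s+1/e)}}$.*

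*(d) If $Y\equiv Y'\pmod{p^s}$ and the supports are disjoint, then $\sum_{Q\in Y,\,Q'\in Y'}\lambda_w(Q-Q')\ge Ds\log p$.*

*Proof.* (a) The closures over $\mathcal O_F$ have the same special fibre.

(b) Both divisors come from one divisor over $\mathcal O_F$, by two maps $\mathcal O_F\to\mathcal O$ that agree modulo $p^s$.

(c) Let $x$ be a closed point of the special fibre of $\mathcal E_{\mathcal O}$, and $y$ its unique preimage under $\alpha$. The local ring $\mathcal O_y$ is free of rank $q$ over $\mathcal O_x$. We can choose local equations for $Y,Y'$ at $y$ of the form $f$ and $f+p^sg$. Their norms are local equations for $\alpha_*Y,\alpha_*Y'$ at $x$.

Modulo $\varpi$, the algebra $\mathcal O_y$ has the form $(\mathcal O_x/\varpi)[t]/(t^q-u)$. The norm of such an algebra in characteristic $p$ is the $q$-th power map, also after base change. So in ${\rm Nm}(f+Xg)=\sum_{i=0}^q c_iX^i$, the coefficients $c_1,\dots,c_{q-1}$ are divisible by $\varpi$. Now put $X=p^s$.

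(d) Let $Q\in Y$. Modulo $p^s$ the section $Q$ factors through $Y'$. So a local equation $f'$ of $Y'$ satisfies
$$\sum_{Q'\in Y'}\lambda_w(Q-Q')=-\log|f'(Q)|_w\ge s\log p.$$
Sum over $Q$. ∎

### Blocks

Let $L=K^{\rm ab}(E_{\rm tors})$ and $\Gamma={\rm Gal}(L/K)$. A *block* is a ${\rm Gal}(\overline K/L)$-orbit of non-torsion points, viewed also as a reduced divisor. The block of $P$ has size $[L(P):L]$. All points of a block $Z$ have the same height, written $\hat h(Z)$.

Two blocks are equal or disjoint. The group $\Gamma$ acts on blocks with open stabilizers. Torsion translations and non-zero $K$-endomorphisms send blocks to blocks.

If two points of a block $Z$ differ by a torsion point $\xi$, then $Z+\xi=Z$. Summing the points of $Z$ gives
$$|Z|\,\xi=0. \tag{2}$$

For a finite place $w\mid v$, put $L_w=LK_v\subset \overline K_v$. This field contains $K_v^{\rm nr}$. The inertia group at $w$ is $I_w={\rm Gal}(L_w/K_v^{\rm nr})\subset\Gamma$.

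## 3. Curves with complex multiplication

We may replace $K$ by its compositum with the CM field. This at most doubles $d$, does not increase $D$, and preserves the property of being abelian over $\mathbb Q$. Now all endomorphisms are defined over $K$, and $L=K^{\rm ab}$.

Call a prime $p$ *admissible* if it is large in terms of $E/K$ and $K$ has a place $v$ with $K_v=\mathbb Q_p$. Fix one such $v$ for each admissible $p$.

An admissible $p$ splits in the CM field. By Deuring's theory [La1, Ch. 13, §4], the reduction at $v$ is ordinary, and its Frobenius lifts to an endomorphism $\pi$ of degree $p$.

The inertia and decomposition groups in $\Gamma$ do not depend on $w\mid v$. By the local Kronecker–Weber theorem, the cyclotomic character identifies the inertia group $I_v$ with $\mathbb Z_p^\times$. The torsion subgroup of the formal group is $T_v=\bigcup_n\ker\pi^n\simeq\mathbb Q_p/\mathbb Z_p$, and $I_v$ acts on it through that character.

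**Lemma 3.** *Let $Z$ be a block of size $D$, and let $p\nmid D$ be admissible. There is an integer $e_p\ge1$, which divides $p-1$ or is divisible by $p$, with the following properties. All blocks below have size $D$, and all congruences hold at every $w\mid v$.*

*(i) If $e_p=1$, some block of height $p\hat h(Z)$ is congruent to $Z$ modulo $p$.*

*(ii) There are $e_p-1$ distinct blocks other than $Z$, of height $\hat h(Z)$, congruent to $Z$ modulo $p^{1/e_p}$.*

*(iii) There are $\min(e_p,p)$ distinct blocks of height $p\hat h(Z)$ that are pairwise congruent modulo $p$.*

*Proof.* The set $\Sigma=\{\tau\in I_v:\tau Z=Z+\xi\text{ for some }\xi\in T_v\}$ is an open subgroup of $\mathbb Z_p^\times$. Let $e_p$ be its index.

Since $p$ is odd, $\Sigma$ has a topological generator $\sigma\ne1$, and $\sigma-1$ is surjective on $T_v$. So there is $\xi\in T_v$ such that $Z'=Z+\xi$ is fixed by $\sigma$. The stabilizer of $Z'$ in $I_v$ is then exactly $\Sigma$.

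As $\Gamma$ is abelian, all $\Gamma$-conjugates of $Z'$ and $\pi Z'$ are defined over $L_w^\Sigma$, which has ramification index $e_p$. By (2), $\pi$ is injective on blocks of size $D$.

(i) Let $\phi\in\Gamma$ be a Frobenius element at $v$. The blocks $\phi^{-1}\pi Z'$ and $Z'$ have the same reduction. By Lemma 2(a), the block $\phi^{-1}\pi Z'-\xi$ is as required.

(ii) Take the blocks $\tau Z'-\xi$, for the non-trivial classes $\tau\in I_v/\Sigma$, and apply Lemma 2(a).

(iii) The blocks $\pi\tau Z'$, for $\tau\in I_v/\Sigma$, are distinct. Indeed, two blocks with the same image under $\pi$ differ by an element of $\ker\pi$. By Lemma 2(c), it suffices to find $\min(e_p,p)$ classes $\tau$ with $\tau Z'\equiv Z'\pmod {p^{1/(p-1)}}$.

If $e_p\mid p-1$, all classes qualify, by Lemma 2(a). Otherwise write $p^{m-1}\,\|\,e_p$ with $m\ge2$. Then $Z'$ is defined over $\mathbb Q_p^{\rm nr}(\zeta_{p^m})$, and $1+p^{m-1}\mathbb Z_p$ has image of order $p$ in $I_v/\Sigma$. Its elements multiply $\zeta_{p^m}$ by $p$-th roots of unity. They therefore act trivially on the integers of that field modulo $p^{1/(p-1)}$, and Lemma 2(b) applies. ∎

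Let $\Delta_\Lambda(n)$ denote the largest divisor of $n$ not exceeding $\Lambda$.

**Proposition 4.** *There is $\Lambda_0=\Lambda_0(E/K)$ with the following property. Let $Z$ be a block of size $D$, let $\Lambda\ge\max(\Lambda_0,\log D)$, and let $\Lambda^2\le X\le\Lambda^3$. If*
$$\sum_{\substack{X/2<p\le X\\ p\ \rm admissible}}\frac1{\Delta_\Lambda(p-1)}\ge\Lambda^2, \tag{3}$$
*then $\hat h(Z)\ge 1/(DX\Lambda)$.*

*Proof.* Put $h=\hat h(Z)$ and $\beta=\log(X/2)/d$. For $\Lambda_0$ large we have $\beta\ge16C_0+64$, and $\log(2MD)\le2\Lambda$ for all $M\le\Lambda^4+1$. Discard from (3) the primes dividing $D$. There are at most $\Lambda$ of them, so the remaining sum is at least $\Lambda^2/2$.

Suppose first that some remaining prime has $e_p>\Lambda$. Then $M=\min(e_p,p)$ satisfies $\Lambda<M\le\Lambda^3$. Apply Lemma 1 with unit weights to the blocks of Lemma 3(iii). Using Lemma 2(d), we get
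$$\tfrac12M^2\beta D\le4XhD^2M^2+2C_0DM^2 .$$
Hence $h\ge1/(DX)$, which suffices.

Now suppose that every remaining prime has $e_p\le\Lambda$. Since $p>\Lambda$, we have $e_p\mid p-1$, and so $e_p\le\Delta_\Lambda(p-1)$. Thus $\sum1/e_p\ge\Lambda^2/2$.

We claim that there are distinct blocks $Y_i\neq Z$, of size $D$ and height at most $B$, and numbers $a_i\ge a$, such that
$$(Z\cdot Y_i)\ge\beta a_iD,\qquad\sum a_i^2\ge\Lambda^2/8, \tag{4}$$
where $(a,B)$ is either $(1,Xh)$ or $(1/\Lambda,h)$.

If at least $\Lambda^2/4$ primes have $e_p=1$, take the blocks of Lemma 3(i), with $a_i=1$. They are distinct because their heights are distinct.

Otherwise $\sum_{e_p\ge2}1/e_p\ge\Lambda^2/4$. Let the $Y_i$ be the distinct blocks supplied by Lemma 3(ii). Let $a_i$ be the sum of $1/e_p$ over the primes that supply $Y_i$. Contributions from different places add, so $(Z\cdot Y_i)\ge\beta a_iD$. Moreover
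$$\sum_i a_i^2\ge\sum_p\frac{e_p-1}{e_p^2}\ge\frac{\Lambda^2}8 .$$
This proves the claim.

Replace $a_i$ by $\min(a_i,\Lambda/2)$, which preserves (4), and pass to a minimal subfamily satisfying (4). Then $\sum a_i^2\le\Lambda^2$. Consequently $\sum a_i\le\Lambda^2/a$, and there are at most $\Lambda^4$ blocks $Y_i$.

Apply Lemma 1 with weight $\Lambda$ on $Z$ and weight $a_i$ on $Y_i$:
$$\tfrac14\beta D\Lambda^3\le16BD^2\Lambda^4/a^2+4C_0D\Lambda^3 .$$
So $B\ge a^2/(D\Lambda)$. In the first case this reads $h\ge1/(DX\Lambda)$. In the second it reads $h\ge1/(D\Lambda^3)$, which is at least $1/(DX\Lambda)$. ∎

## 4. Proof of Theorem 1

It suffices to verify (3) for $X=\Lambda^{3-\delta}$ and all large $\Lambda$. We then apply Proposition 4 with $\Lambda$ equal to the larger of $\log D$ and a constant.

### General $K$

Ford's results [F, Theorems 1(v) and 6] imply the following. Let $X>10^5$, $100\le y\le\sqrt X$ and $2y\le y^{1+u}\le y^2$. Then at most $C_1u^{1/12}X/\log X$ primes $p\le X$ have a divisor of $p-1$ in $(y,y^{1+u}]$, where $C_1$ is absolute. (Ford's exponent is $0.086\ldots>1/12$.)

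By the prime ideal theorem, $(X/2,X]$ contains at least $X/(3d\log X)$ admissible primes when $X$ is large.

Put $\delta=\delta_0d^{-12}$, $y=\Lambda^{1-2\delta}$ and $u=2\delta/(1-2\delta)$, so that $y^{1+u}=\Lambda$. For a small absolute $\delta_0$ we have $C_1u^{1/12}\le1/(6d)$. Then at least $X/(6d\log X)$ admissible primes in $(X/2,X]$ satisfy $\Delta_\Lambda(p-1)\le y$. The sum in (3) is therefore at least $\Lambda^{2+\delta}/(6d\log X)$, which exceeds $\Lambda^2$ for large $\Lambda$.

### Abelian $K$

Choose an even $M$ with $K\subset\mathbb Q(\zeta_M)$. All large primes $p\equiv1\pmod M$ are admissible. Put $X=\Lambda^{17/6}$, $\alpha=3/17$, and
$$\mathcal A=\{(p-1)/M:\ X/2<p\le X,\ p\equiv1+M \ ({\rm mod}\ M^2)\}.$$
The elements of $\mathcal A$ are prime to $M$. We sift by the primes $q\nmid M$ with $q\le X^\alpha$. These have local density $1/(q-1)$, and we put $V=\prod_q(1-\frac1{q-1})\asymp1/\log X$. By the Bombieri–Vinogradov theorem, $\mathcal A$ has level of distribution $X^{1/2-o(1)}$.

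We use the linear sieve [FI, Ch. 12]. Its lower function is $2e^\gamma\log(s-1)/s$ for $2\le s\le4$, and its upper function is $2e^\gamma/s$ for $0<s\le3$. The lower bound, with $s=1/(2\alpha)=17/6$, shows that the number of survivors is at least
$$\big(4e^\gamma\alpha\log\tfrac{11}6+o(1)\big)|\mathcal A|V.$$

Fix a small $\eta>0$, and remove the survivors having a prime factor $X^t$ with $5/17-\eta<t\le6/17$. For each such prime, apply the upper bound sieve to its multiples in $\mathcal A$, with $s=(1/2-t)/\alpha$. Each modulus occurs at most once among the remainder terms, so Bombieri–Vinogradov again controls their sum. The number removed is at most
$$\Big(2e^\gamma\alpha\int_{5/17-\eta}^{6/17}\frac{dt}{t(\frac12-t)}+o(1)\Big)|\mathcal A|V=\big(4e^\gamma\alpha\log\tfrac{42}{25}+O(\eta)+o(1)\big)|\mathcal A|V .$$
Since $11/6>42/25$, there remain $\gg X/\log^2X$ elements when $\eta$ is small.

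A divisor of a remaining element that does not exceed $\Lambda=X^{2\alpha}$ is either $1$ or a prime at most $X^{5/17-\eta}$. So the corresponding $p$ satisfies $\Delta_\Lambda(p-1)\le MX^{5/17-\eta}$. The sum in (3) is thus $\gg X^{12/17+\eta}/\log^2X$. This exceeds $\Lambda^2=X^{12/17}$ for large $\Lambda$. ∎

**Remark.** Better information on shifted primes lowers the exponent further. Let $2/3<\vartheta<1$. Suppose that, for all large $X$, there are $X^{1-o(1)}$ admissible $p\in(X/2,X]$ such that $p-1$ has a prime factor $\gg X^\vartheta$. Then Proposition 4 gives the exponent $1+2/\vartheta+\varepsilon$. Conjecturally every $\vartheta<1$ is allowed, which would give $3+\varepsilon$.

Proposition 2.1 of the preprint [O] supplies $\vartheta=0.9$ for CM curves over $\mathbb Q$ whose CM field is not $\mathbb Q(\sqrt{-3})$. Granting that result, the exponent for those curves is $29/9+\varepsilon$. Theorems 1 and 2 do not use it.

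## 5. Proof of Theorem 2

The CM case follows from Theorem 1 applied over the compositum of $K$ and the CM field. So assume that $E$ has no complex multiplication.

Let $v\mid p$ be a place of good supersingular reduction, with $p$ odd and absolute ramification index $e$. Put $T=E[p^\infty]$. Every point of $T$ reduces to $0$ at every $w\mid v$.

Call a block *free* if no two distinct points of it differ by an element of $T$. Conjugates, torsion translates and $p$-power multiples of a free block are free, of the same size. For any $n\ge0$, two blocks $Y,Y'$ are $T$-translates of each other if and only if $p^nY,p^nY'$ are.

**Proposition 5.** *For every $\varepsilon>0$ there is $c=c(E/K,v,\varepsilon)>0$ such that every free block $Z$ of size $D=p^aD'$, with $p\nmid D'$, satisfies*
$$\hat h(Z)\ge c\,p^{-2a}D^{-1-\varepsilon}.$$

*Deduction of Theorem 2.* Fix $t\ge1/\varepsilon$ supersingular places with distinct odd residue characteristics. Let $Z$ be the block of $P$, of size $D$. For one of these places, the exact power $p^a$ dividing $D$ is at most $D^{1/t}\le D^\varepsilon$.

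By (2), the block $p^aZ$ is free. Its size divides $D$. Proposition 5 gives $p^{2a}\hat h(P)\ge cp^{-2a}D^{-1-\varepsilon}$, so $\hat h(P)\ge cD^{-1-5\varepsilon}$. ∎

It remains to prove Proposition 5.

### 5.1. The Galois group

We have $\Gamma\subset{\rm Gal}(K^{\rm ab}/K)\times\prod_\ell{\rm GL}_2(\mathbb Z_\ell)$. Let $\rho$ be the projection to ${\rm GL}_2(\mathbb Z_p)$.

Let $A\subset{\rm Gal}(K^{\rm ab}/K)$ be the inertia group at $v$. It is a quotient of $\mathcal O_{K_v}^\times$, hence the product of a finite abelian group and a power of $\mathbb Z_p$. Embed it in some ${\rm GL}_r(\mathbb Z_p)$. Put
$$N=\Gamma\cap\big(A\times{\rm GL}_2(\mathbb Z_p)\big)\subset{\rm GL}_{r+2}(\mathbb Z_p),$$
where the components at $\ell\ne p$ are trivial. This is a closed normal subgroup of $\Gamma$. By good reduction it contains $I_w$ for every $w\mid v$. An element $g\in\Gamma$ acts on $N$ by conjugation by ${\rm diag}(1,\rho(g))$.

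Let $N(n)$ and $I_w(n)$ be the subgroups of matrices congruent to $1$ modulo $p^n$. Let $\mathfrak n$ and $\mathfrak i_w$ be the intersections of ${\rm Lie}\,N$ and ${\rm Lie}\,I_w$ with $M_{r+2}(\mathbb Z_p)$. The groups $I_w$ are conjugate, so there is a single $n_0\geq 1$ with
$$N(n)=\exp(p^n\mathfrak n),\qquad I_w(n)=\exp(p^n\mathfrak i_w)\qquad(n\ge n_0).$$
Each $N(n)$ is normal in $\Gamma$, and $[N(n),N(n')]\subset N(n+n')$. For $n_0\le n\le n'\le2n$, the map $x\mapsto\exp(p^nx)$ induces a group isomorphism
$$\mathfrak n/p^{n'-n}\mathfrak n\simeq N(n)/N(n'). \tag{5}$$

**Lemma 6.** *There is an integer $c_1\ge0$ such that $p^{c_1}\mathfrak n\subset\sum_{w\mid v}\mathfrak i_w$, and such that some $z\in\mathfrak n$ has $\mathfrak{gl}_2$-component $p^{c_1}{\rm Id}$.*

*Proof.* We use two theorems of Serre [Se, Ch. IV, §2.2 and A.2.2]. First, $\rho(\Gamma)$ is open in ${\rm GL}_2(\mathbb Z_p)$. Second, at a supersingular place, ${\rm Lie}\,\rho(I_w)$ is $\mathfrak{gl}_2$ or a non-split Cartan subalgebra. In particular it contains the scalars, which gives $z$ for all large $c_1$. It also contains a non-scalar element.

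Let $V$ be the $\mathbb Q_p$-span of the $\mathfrak i_w$. It is stable under $\Gamma$. It contains a non-zero element of the form $gxg^{-1}-x$, and this lies in $0\oplus\mathfrak{sl}_2$. Since $\mathfrak{sl}_2$ is irreducible under $\rho(\Gamma)$, the space $V$ contains $0\oplus\mathfrak{sl}_2$.

Also, $V$ projects onto ${\rm Lie}\,A$, because $I_w$ projects onto $A$. The kernel of ${\rm Lie}\,N\to{\rm Lie}\,A$ lies in $0\oplus\mathfrak{sl}_2$, because $\det\rho$ factors through ${\rm Gal}(K^{\rm ab}/K)$. Hence $V={\rm Lie}\,N$. ∎

**Lemma 7.** *After enlarging $n_0$, the following holds. For each $j\ge1$ there is $s_j>0$ such that, for all $n\ge n_0$, all $w\mid v$, all $\tau\in I_w(n)$ and all effective divisors $W$ over $L_w$ fixed by $I_w(n+j)$,*
$$\tau W\equiv W\pmod{p^{s_j}}.$$

*Proof.* By conjugacy it suffices to treat one $w$. Write $I=I_w$. Sen's theorem [Sen] compares the upper ramification filtration with the Lie filtration: there is a constant $c$ with
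$$I^{en+c}\subset I(n)\subset I^{en-c}\qquad\text{for all large }n.$$
Put $u=en-c$ and $c'=\lceil(2c+1)/e\rceil$. For large $n$ we have $u\ge1$, $I(n)\subset I^u$ and $I^{u-1}\subset I(n-c')$.

Let $F$ be the fixed field of $I(n+j)$, and let $G={\rm Gal}(F/K_v^{\rm nr})$. Then $|G^{u-1}|\le p^{(j+c')\dim I}$. The image of $\tau$ lies in $G^u=G_{\psi(u)}$, where $\psi$ is the Herbrand function. So for $x\in\mathcal O_F$,
$${\rm ord}_F(\tau x-x)\ge\psi(u)=\int_0^u[G:G^t]\,dt\ge\frac{|G|}{|G^{u-1}|}.$$
Since ${\rm ord}_F(p)=e|G|$, Lemma 2(b) applies with $s_j=e^{-1}p^{-(j+c')\dim I}$. ∎

### 5.2. Reduction to a bounded family

Put $\theta=|{\rm GL}_2(\mathbb Z/p^{c_1+1})|^{-1}$. Fix $j>c_1$ so large that
$$\frac{\theta\,\varepsilon\,(p^{j-c_1}-1)}{2d}\ge C_0+8. \tag{6}$$
From now on, constants may depend on $E/K$, $v$ and $\varepsilon$, but not on $Z$.

**Claim.** *There are constants $C\ge1$ and $s>0$ with the following property. For every $Z$ as in Proposition 5, there are a family $\mathcal F$ of free blocks of size $D$ and a set $\Omega$ of places above $v$ such that:*

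1. *$1\le|\mathcal F|\le C$, and every member of $\mathcal F$ has height at most $Cp^{2a}\hat h(Z)$;*
2. *$\mu_v(\Omega)\ge\theta$;*
3. *for each $w\in\Omega$ and $Y\in\mathcal F$, there are $p^{j-c_1}$ members of $\mathcal F$, no two of them $T$-translates of each other, that are congruent to $Y$ modulo $p^s$ at $w$.*

*The Claim implies Proposition 5.* The reduction of $[p]$ is purely inseparable of degree $p^2$. By iterating Lemma 2(c), we find a constant $n_1$ such that, for $n>n_1$, multiplication by $p^n$ turns a congruence modulo $p^s$ into one modulo $p^{(n-n_1)/e}$. Take
$$n=n_1+\Big\lceil\frac{\varepsilon\log(2CD)}{2\log p}\Big\rceil .$$
Let $Y_1,\dots,Y_M$ be the distinct blocks $p^nY$ with $Y\in\mathcal F$. Their heights are at most $B=Cp^{2a+2n}\hat h(Z)$.

At each $w\in\Omega$, each $Y_i$ is congruent modulo $p^{(n-n_1)/e}$ to at least $p^{j-c_1}-1$ of the others. By Lemma 2(d), the inequality $d_v\ge e$, and (6),
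$$\sum_{i\ne k}(Y_i\cdot Y_k)\ge(C_0+8)MD\log(2CD).$$
Since $M\le C$, Lemma 1 with unit weights gives $B\ge1/(CD)$. As $p^{2n}\ll D^\varepsilon$, Proposition 5 follows. ∎

The rest of the paper proves the Claim.

### 5.3. Normalizing the block

Let $\Sigma$ be the open subgroup of those $\gamma\in N$ for which $\gamma Z$ is a $T$-translate of $Z$. Put $m_0=n_0+2j$, and let $m$ be the least integer $\ge m_0$ with $N(m)\subset\Sigma$.

For $\gamma\in N(m)$ write
$$\gamma Z=Z+b(\gamma).$$
Since $Z$ is free, $b(\gamma)\in T$ is unique, and $b$ is a cocycle.

With $z$ as in Lemma 6, the element $\sigma=\exp(p^mz)\in N(m)$ is central. The operator $\sigma-1$ acts on $T$ as $p^{m+c_1}$ times a unit, so it is surjective. After translating $Z$ by an element of $T$, we may therefore assume $b(\sigma)=0$. The equality $b(\sigma\gamma)=b(\gamma\sigma)$ then gives $(\sigma-1)b(\gamma)=0$. Thus $b$ takes values in $E[p^{m+c_1}]$.

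Now replace $Z$ by $p^{c_1+2j}Z$. These two changes preserve $D$, $\Sigma$ and $m$, and multiply the height by a constant. So it suffices to prove the Claim for the new $Z$.

The cocycle $b$ now takes values in $E[p^{m-2j}]$, on which $N(m)$ acts trivially. Every element of $N(2m-2j)$ is a $p^{m-2j}$-th power in $N(m)$. Hence
$$b:N(m)\to E[p^{m-2j}]\ \text{ is a homomorphism vanishing on }N(2m-2j). \tag{7}$$

### 5.4. The case $m=m_0$

By (7), $Z$ is fixed by $N(2m_0)$.

Some power of the Frobenius endomorphism of a supersingular curve is multiplication by a power of $p$. Fix $w_0\mid v$. We can therefore choose a power $\phi$ of a Frobenius element at $w_0$, independently of $Z$, such that:

- $\phi$ acts on the reduced curve as $[p^f]$ for some $f\ge1$;
- $\rho(\phi)\equiv1\pmod{p^{2m_0}}$.

On the torsion of order prime to $p$, the element $\phi$ acts as the scalar $p^f$. Hence $g\phi g^{-1}\phi^{-1}\in N(2m_0)$ for all $g\in\Gamma$.

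Let $\mathcal F$ consist of the blocks
$$Y_i=\phi^{-i}p^{fi}Z\qquad(0\le i<p^j).$$
Their heights $p^{2fi}\hat h(Z)$ are distinct, so no two are $T$-translates. They are fixed by $N(2m_0)$, and they do not change if $\phi$ is replaced by a conjugate.

At any $w\mid v$, use the conjugate of $\phi$ lying in the decomposition group of $w$. This shows that $Y_i$ and $Z$ have the same reduction at $w$. Both are defined over the fixed field of $I_w(2m_0)$, whose ramification index is a constant. Lemma 2(a) now proves the Claim, with $\Omega$ the set of all $w\mid v$.

### 5.5. The case $m>m_0$

In this case $N(m-1)\not\subset\Sigma$.

By (5), the group $N(m-j)/N(2m-2j)$ is abelian and killed by $p^{m-j}$. The module $E[p^{m-j}]$ is injective over $\mathbb Z/p^{m-j}$. So by (7), $b$ extends to a homomorphism
$$b:N(m-j)\to E[p^{m-j}]$$
vanishing on $N(2m-2j)$. Since $N(m-j)$ acts trivially on $E[p^{m-j}]$, the formula
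$$\gamma*Y=\gamma Y-b(\gamma)$$
defines an action of $N(m-j)$ on blocks.

Let $\mathcal G$ be the orbit of $Z$ under this action. The normal subgroup $N(m)$ fixes $Z$ under $*$. The action on $\mathcal G$ therefore factors through the abelian group $N(m-j)/N(m)\simeq\mathfrak n/p^j\mathfrak n$. Put
$$\mathcal F=\{p^{a+j}Y:Y\in\mathcal G\}.$$
This family satisfies part 1 of the Claim.

**Lemma 8.** *For all $w\mid v$, all $\tau\in I_w(m-j)$ and all $Y\in\mathcal G$, we have at $w$*
$$p^{a+j}(\tau*Y)\equiv p^{a+j}Y\pmod{p^{s_j}}.$$

*Proof.* The idea is to split $p^aY$ into its centre of mass and a centred divisor, and to treat the two separately. All congruences below are modulo $p^{s_j}$.

Let $S\in E(L)$ be the sum of the points of $Y$. The map $[D']$ is finite étale on $\mathcal E$, and $L_w\supset K_v^{\rm nr}$. So there is $R\in E(L_w)$ with $D'R=S$.

Let $\nu\in I_w(m)$. Then $\nu Y=Y+b(\nu)$, and so $\nu S=S+Db(\nu)$. The point $\nu R-R-p^ab(\nu)$ is killed by $D'$ and reduces to $0$. Hence it vanishes:
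$$\nu R=R+p^ab(\nu)\qquad(\nu\in I_w(m)). \tag{8}$$

*The centred divisor.* By (8), the divisor $W=p^aY-R$ is fixed by $I_w(m)$. Lemma 7 gives
$$\tau W\equiv W. \tag{9}$$

*The centre.* Put $U=\tau R-R$, and let $\nu\in I_w(m)$. The commutator $\tau^{-1}\nu^{-1}\tau\nu$ lies in $I_w(2m-j)$, so it fixes $R$ by (7) and (8). Thus $\nu\tau R=\tau\nu R$, and
$$\nu U=(\tau-1)\nu R=U+p^a(\tau-1)b(\nu)=U.$$
So Lemma 7 applies to the point $U$, and gives $\tau^iU\equiv U$ for all $i$. Since $\tau^{p^j}\in I_w(m)$, equation (8) yields
$$p^jU\equiv\sum_{i=0}^{p^j-1}\tau^iU=\tau^{p^j}R-R=p^{a+j}b(\tau). \tag{10}$$

Finally, (9), Lemma 2(c) and (10) give
$$p^{a+j}(\tau*Y)=[p^j]_*(\tau W)+\big(p^jR+p^jU-p^{a+j}b(\tau)\big)\equiv[p^j]_*W+p^jR=p^{a+j}Y.\qquad∎$$

It remains to find many places at which inertia has large orbits. Put
$$\mathfrak s=\{x\in\mathfrak n:\exp(p^{m-j}x)\in\Sigma\}.$$
By (5), this is an additive subgroup of $\mathfrak n$. It contains $p^j\mathfrak n$, but does not contain $p^{j-1}\mathfrak n$. By Lemma 6, there are $w_0\mid v$ and $x\in\mathfrak i_{w_0}$ with $p^{j-1-c_1}x\notin\mathfrak s$. Let
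$$\Omega=\{gw_0:\ g\in{\rm Gal}(\overline K/K),\ \rho(g)\equiv1\ ({\rm mod}\ p^{c_1+1})\}.$$
Then $\mu_v(\Omega)\ge\theta$, which is part 2 of the Claim.

Let $w=gw_0\in\Omega$, and put $x'=gxg^{-1}\in\mathfrak i_w$. We have $x'-x\in p^{c_1+1}\mathfrak n$, so $p^{j-1-c_1}x'\notin\mathfrak s$. The element $\tau=\exp(p^{m-j}x')\in I_w(m-j)$ therefore satisfies
$$\tau^i\notin\Sigma\qquad\text{for }0<i<p^{j-c_1}.$$

It follows that no two of the blocks $\tau^i*Z$, for $0\le i<p^{j-c_1}$, are $T$-translates. The action on $\mathcal G$ is transitive, abelian, and preserves the relation of being $T$-translates. So the same holds for the blocks $\tau^i*Y$, for every $Y\in\mathcal G$, and hence for their multiples by $p^{a+j}$. By Lemma 8, these multiples are all congruent to $p^{a+j}Y$ modulo $p^{s_j}$ at $w$.

This is part 3 of the Claim. Proposition 5 and Theorem 2 follow. ∎
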